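\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{array}
\usepackage[margin=2.66cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\newcommand{\enc}[1]{\langle #1\rangle}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\TS}{\mathrm{TS}}
\newcommand{\TM}{\mathcal{M}}
\newcommand{\CM}{\mathcal{C}}
\newcommand{\Tag}{\mathcal{T}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Undecidability in binary 3-tag systems\\ and the exact boundary for Post's problem of tag}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1921 Post's attempt to decide the halting problem for tag systems stopped at two classes: two symbols with deletion number 3, and three symbols with deletion number 2. We prove that both classes contain universal systems. In particular, Post's example $0\rightarrow 00$, $1\rightarrow 1101$, with deletion number 3, becomes universal when $1101$ is replaced by a suitable longer word. More generally, we give a universal binary tag system for every deletion number at least 3. Earlier universal tag systems have either a large alphabet or a large deletion number. Our systems simulate $t$ steps of a Turing machine in time $O(t^2\log t)$.

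With the known decidability results, this completes the classification of tag systems by number of symbols $\mu$ and deletion number $\beta$: the halting and reachability problems are decidable if and only if $(\mu-1)(\beta-1)\leqslant 1$. As further applications, each of the other classes contains a system with a P-complete prediction problem, and there is a universal cyclic tag system with six appendants.
\end{abstract}

\section{Introduction}
A tag system repeatedly reads the first symbol of a word, appends a word determined by that symbol, and deletes the first $\beta$ symbols. Post~\cite{Post1943,Post1965} studied these systems in 1920--21, hoping to decide their behaviour by working upwards through the classes $\TS(\mu,\beta)$ of systems with $\mu$ symbols and deletion number $\beta$. He reported solutions for $\mu=1$, for $\beta=1$, and for $\TS(2,2)$. The next two classes defeated him. He found $\TS(3,2)$ to be of ``bewildering complexity'', and in $\TS(2,3)$ he found even the single system $0\rightarrow00$, $1\rightarrow1101$ ``intractable''. Whether these two classes are decidable has remained open~\cite{DeMol2009,Lagarias}.

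Minsky~\cite{Minsky1961} proved tag systems universal, and each of Post's two parameters has since been minimised at the expense of the other. Cocke and Minsky~\cite{Cocke1964} reached deletion number 2, and Maslov~\cite{Maslov1964} proved undecidability for every deletion number at least 2. These systems have large alphabets: the smallest universal 2-tag system in De Mol's survey~\cite{DeMol2009} has 480 symbols. Neary~\cite{Neary2013,Neary2015} reached two symbols, with rules of the form $b\rightarrow b$, $c\rightarrow u$. Binary tag systems led to the undecidability of the Post correspondence problem for five pairs of words~\cite{Neary2015} and, in recent work of Halava and Salo~\cite{HalavaSalo}, for four pairs. In these constructions different instructions of a simulated cyclic tag system are stored in different residue classes of positions in $u$ modulo $\beta$, so the deletion number grows with the simulated program. In~\cite{HalavaSalo}, for example, it is 24 times the number of instructions. Neary and Woods~\cite{NearyWoodsSurvey} list the search for the smallest universal tag systems as an open problem.

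Here we minimise the two parameters together. Theorem~\ref{thm:main} gives universal systems in $\TS(3,2)$ and in $\TS(2,\beta)$ for every $\beta\geqslant3$. Thus the classes that Post reported solving are the only decidable ones (Theorem~\ref{thm:classification}). Each of our systems has just one long rule, and for deletion number 3 the other rule can be Post's own $0\rightarrow00$. The inputs are finite words, the systems halt in the usual sense, and the simulation takes polynomial time.

With deletion number 3 there are only three ways to read $u$, so an instruction cannot be selected in one pass over the dataword. We produce the whole program at once and let the unwanted instructions die out over many passes. The difficulty is that every copy of $u$, wanted or not, displaces the rest of the dataword. A displacement by a multiple of a high power of 3 has no effect at first, but it becomes visible after enough passes. So the displacements have to be controlled exactly. We do this by translating the tag system into an operation on lists of numbers, in which the whole effect of one entry on the others is a single number, its weight. We then design $u$ so that the weights take prescribed values.

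We use several earlier ideas. Passing information through the length of a word modulo $\beta$ goes back to Cocke and Minsky~\cite{Cocke1964}. Storing a program in one appendant, and halting by arranging that only $b$ is read, are due to Neary~\cite{Neary2013}. Lemma~\ref{lem:counting} locates a tape cell by a variant of the repeated halving of Neary and Woods~\cite{NearyWoods2006,WoodsNeary2006}. Lemma~\ref{lem:expansion} uses expansions in a rational base, as studied in~\cite{AFS2008}. The proof of Theorem~\ref{thm:main} is self-contained.

For the decidable side of the classification we rely on published results. Halting and reachability are decidable for deletion number 1 (Wang~\cite{Wang1963}, S.~Cook~\cite{Cook1966}) and for $\TS(2,2)$ (De Mol~\cite{DeMol2010}). Our words $u$ are extremely long, and our results do not settle the behaviour of individual systems with short rules, such as Post's example or De Mol's three-symbol system for the Collatz problem~\cite{DeMol2008}. They do show that no algorithm handles all the systems in either of the classes to which these two belong.

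\section{Preliminaries}
The length of a word or list $w$ is $|w|$, and its positions are numbered from 0. If $X$ is a list of numbers, then $X+z$ is the list obtained by adding $z$ to every entry. Turing machines are deterministic, have a single one-way infinite tape, and never move off its left end.

\subsection{Tag systems}\label{sec:tag}
\begin{definition}
A tag system is given by a finite alphabet $\Sigma$, a rule $x\rightarrow R(x)\in\Sigma^\ast$ for each $x\in\Sigma$, and a deletion number $\beta\geqslant1$. A step on a dataword $w$ with $|w|\geqslant\beta$ and first symbol $x$ deletes the first $\beta$ symbols and appends $R(x)$. We say that the step reads $x$. The system halts when $|w|<\beta$.
\end{definition}
The \emph{halting problem} asks whether a system halts from a given dataword. The \emph{reachability problem} asks whether one given dataword leads to another. We call a symbol of the dataword \emph{live} if its position is divisible by $\beta$. A step does not change which of the remaining symbols are live, and only live symbols are ever read.

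We treat two forms of tag system together. Each comes with numbers $p$ and $v$.
\begin{itemize}
\item[(A)] The deletion number is $\beta\geqslant3$ and the rules are $b\rightarrow b^p$, $c\rightarrow u$, where $1\leqslant p<\beta$ and $\gcd(p,\beta)=1$. We put $v=\beta$.
\item[(B)] The deletion number is $\beta=2$ and the rules are $b\rightarrow b$, $d\rightarrow c$, $c\rightarrow u$. We put $p=1$ and $v=4$.
\end{itemize}
Fix one of the forms, together with $\beta$ and $p$, and let
\[
q=\beta-p,\qquad \tau=v/p,\qquad [t]=1+\tau+\dots+\tau^{t-1}.
\]
In both forms $v\geqslant3$, $\tau>1$, and each of $p$, $q$ and $v-p$ is coprime to $v$. Congruences modulo powers of $v$ are taken in the ring $\Zset[1/p]$. In this ring $\tau$ is $v$ times a unit, and every element is congruent modulo $v^t$ to an integer. Note that $[t]\equiv[t']\pmod{v^m}$ whenever $t,t'\geqslant m$. On a first reading one may take $p=1$ and $\beta=v=\tau=3$, so that the ring is $\Zset$.

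\subsection{List systems}
For a sequence $\lambda=(\lambda_0,\dots,\lambda_{\ell-1})$ and $0\leqslant k<\ell$ we write
\[
\Pi_k(\lambda)=p\sum_{i<k}\lambda_i+\beta\sum_{i>k}\lambda_i,\qquad
\pi(k,\ell)=\Pi_k(1,\dots,1)=pk+\beta(\ell-1-k).
\]
\begin{definition}\label{def:list}
A list system consists of an integer $H\geqslant4\beta$ divisible by $v-p$ and a set $E\subseteq\{0,\dots,H\}$. It maps a list $X=(x_0,\dots,x_{\ell-1})$ over $\Zset[1/p]$ to the list $G(X)$ obtained by replacing each $x_k$ with the numbers
\[
\frac{x_k+H\pi(k,\ell)-e}{\tau}\qquad\text{for all }e\in E\text{ with }e\equiv x_k+H\pi(k,\ell)\pmod v,
\]
taken in increasing order of $e$.
\end{definition}
A list system defines a tag system $\Tag$ as follows. The word $u$ has length $p+qH$. At the positions in $E$ it has the symbol $c$ in form (A), and the symbol $d$ in form (B). All its other symbols are $b$.

Let $w$ be a dataword that has length divisible by $q$ and no live $d$. Let its live $c$ symbols be at positions $\beta y_0<\dots<\beta y_{\ell-1}$. We say that $w$ \emph{represents} the list $(x_0,\dots,x_{\ell-1})$ if, for all $k$,
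\begin{equation}\label{eq:represent}
z_k:=\frac{|w|}{q}-y_k\geqslant\beta\qquad\text{and}\qquad x_k=p\Bigl(z_k-\frac{\beta H}{v-p}\Bigr).
\end{equation}

\begin{lemma}\label{lem:taglist}
If $w$ represents a non-empty list $X$, then after at least one and at most $O(|w|)$ steps $\Tag$ reaches a dataword that represents $G(X)$. If $w$ represents the empty list, then $\Tag$ halts within $|w|$ steps.
\end{lemma}
\begin{proof}
Reading $b$ changes the length by $-q$, and reading $c$ changes it by $qH-q$. If the list is empty then only $b$ is ever read, which proves the second statement.

Otherwise number the steps from 0 and run steps $0,\dots,y_{\ell-1}$. Before step $y$ the length is at least $|w|-qy\geqslant qz_{\ell-1}\geqslant\beta$, so all these steps are possible. Measure positions from the start of $w$, counting deleted symbols. The copy of $u$ appended in step $y_k$ begins at position $|w|+py_k+kqH$. Its symbol at offset $e\in E$ is therefore live if and only if
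\[
y'=(|w|+py_k+kqH+e)/\beta
\]
is an integer. After the $m=y_{\ell-1}+1$ steps the length is $|w|-qm+\ell qH$, and such a live symbol has position $\beta(y'-m)$ in the current dataword. Its $z$-value, defined as in~\eqref{eq:represent}, is $z'=|w|/q+\ell H-y'$. Substituting for $y'$ gives
\begin{equation}\label{eq:pass}
\beta z'=pz_k+\beta H+H\pi(k,\ell)-e.
\end{equation}
The symbol is live exactly when the right side is divisible by $\beta$, and then $z'\geqslant H/2$ because $e\leqslant H$.

In form (B) these live symbols are $d$ symbols, and we continue until all of them have been read. The same calculation, for an appendant of length 1, shows that a live $d$ with value $z'$ gives a live $c$ exactly when $z'$ is even, and that the value of this $c$ is $z'/2\geqslant H/4$.

So in both forms the values of the new live $c$ symbols are, in order, the integers among the numbers $(pz_k+\beta H+H\pi(k,\ell)-e)/v$, and they are at least $H/4\geqslant\beta$. The change of variable from $z$ to $x$ in~\eqref{eq:represent} turns this into Definition~\ref{def:list}.
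\end{proof}

We identify a number $x$ with the list $(x)$ of length one. Its \emph{weight} over $m$ steps is
\[
\wt_m(x)=\sum_{t=0}^{m-1}\tau^t\,|G^t(x)|.
\]

\begin{lemma}\label{lem:translate}
For $x,z\in\Zset[1/p]$ and $0\leqslant t\leqslant m$ we have $G^t(x+\tau^mz)=G^t(x)+\tau^{m-t}z$. In particular, $|G^t(x)|$ for $t\leqslant m$ and $\wt_m(x)$ depend only on $x$ modulo $v^m$.
\end{lemma}
\begin{proof}
By Definition~\ref{def:list}, $G(X+\tau z)=G(X)+z$ for every list $X$.
\end{proof}

The next lemma lets us follow the entries of a list one at a time. We guess the weight of each entry, and it is enough to check that the guesses are consistent with each other.

\begin{lemma}\label{lem:separate}
Let $X=(x_0,\dots,x_{\ell-1})$ and $\lambda=(\lambda_0,\dots,\lambda_{\ell-1})$ be lists over $\Zset[1/p]$, and put $Y_k=x_k+H\Pi_k(\lambda)$. If $\wt_m(Y_k)=\lambda_k$ for every $k$, then $|G^t(X)|=\sum_k|G^t(Y_k)|$ for $t\leqslant m$, and $G^m(X)$ is the concatenation of $G^m(Y_0),\dots,G^m(Y_{\ell-1})$.
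\end{lemma}
\begin{proof}
Let
\[
P_{k,t}=\Pi_k\bigl(|G^t(Y_0)|,\dots,|G^t(Y_{\ell-1})|\bigr),\qquad Q_{k,t}=H\sum_{i=t}^{m-1}\tau^{i-t}P_{k,i}.
\]
We show by induction on $t\leqslant m$ that $G^t(X)$ is the concatenation of the lists $G^t(Y_k)-Q_{k,t}$. This suffices because $Q_{k,m}=0$. The hypothesis gives $Q_{k,0}=H\Pi_k(\lambda)$, which is the case $t=0$.

Let $t<m$, and let $y$ be an entry of $G^t(Y_k)$ at which $\pi$, computed within $G^t(Y_k)$, has the value $\pi_0$. The corresponding entry of $G^t(X)$ is $y-Q_{k,t}$, and there $\pi$ has the value $\pi_0+P_{k,t}$. Now
\[
y-Q_{k,t}+H(\pi_0+P_{k,t})=y+H\pi_0-\tau Q_{k,t+1}.
\]
So the two entries use the same elements of $E$, and the resulting entries differ by $Q_{k,t+1}$, as required.
\end{proof}

\subsection{Counting machines}
Our list systems will simulate the following model, in which letters communicate only by counting modulo $v$.

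\begin{definition}
A counting machine has a finite alphabet in which each letter is active, passive or final. A non-empty word is legal if it has no final letter and its number of active letters is either divisible by $v$ or equal to 1. Put $\chi=0$ in the first case and $\chi=1$ in the second. An occurrence of a letter $a$ in a legal word makes the observation $(i,\chi)$, where $i$ is the number of active letters strictly to its left, modulo $v$. Its situation is $\sigma=(a,i,\chi)$.

The machine has a non-empty word $f(\sigma)$ for each situation $\sigma$. A step on a legal word replaces all letters simultaneously, each by the word for its situation. The machine halts when all letters are final.
\end{definition}
Thus the situations of a non-final letter $a$ are $(a,i,0)$ for $0\leqslant i<v$, the situation $(a,0,1)$ and, if $a$ is passive, the situation $(a,1,1)$.

\begin{lemma}\label{lem:counting}
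For every Turing machine $\TM$ one can construct a counting machine $\CM$ that simulates $\TM$ and halts if and only if $\TM$ halts. Every word reached before halting is legal. While $\TM$ has used at most $L\geqslant2$ cells, including its input, the words have length $O(L)$ and each step of $\TM$ takes $O(\log L)$ steps of $\CM$.
\end{lemma}
\begin{proof}
The word consists of $v^m$ cells, $m\geqslant1$, with addresses $0,\dots,v^m-1$. A cell holds a tape symbol, four flags called \emph{head}, \emph{used}, $P$ and $Q$, two base-$v$ digits, and a copy of the state of a finite control. All cells observe the same $\chi$, so the control can branch on $\chi$ while its copies stay equal. The used cells are the input cells and the visited cells. They form a prefix of the word, of length at most $v^{m-1}$. Initially $m$ is least with this property.

We use only three kinds of step. In a \emph{local} step no cell is active. In a \emph{query} the head cell is active if it has some specified property, and no other cell is active. A bounded number of queries tells the control the contents of the head cell. In a \emph{count} the active cells are those with a specified flag, and their number will always be a power of $v$. The control learns whether there is just one of them, and each of them learns its rank among them modulo $v$. The word is legal in all three cases.

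Queries and local steps suffice to read and rewrite the scanned symbol and update the state. Suppose the head is to move from address $x$ to $x'=x\pm1$. Set $P$ and $Q$ in all cells, and store a carry $\pm1$ in the control. We maintain the invariant that after $k$ rounds $P$ marks the addresses congruent to $x$ modulo $v^k$, and $Q$ marks those congruent to $x'$.

A round starts by counting the $P$ cells. If there is only one, then $k=m$ and the loop ends. Otherwise the $Q$ cells are counted too. Each flagged cell now knows digit $k$ of its own address, since this digit is its rank modulo $v$. The control queries digit $k$ of $x$, and computes digit $k$ of $x'$ and the new carry. Cells whose digit differs from that of $x$ drop $P$, and those whose digit differs from that of $x'$ drop $Q$.

When the loop ends, $Q$ marks only $x'$, and the control has seen digit $m-1$ of $x'$. If this digit is 0, the $Q$ cell becomes the head cell and is marked used. Otherwise $x'=v^{m-1}$, and exactly the first $v^{m-1}$ cells are used. In this case every unused cell is replaced by $v+1$ unused blank cells. The length becomes $v^{m-1}+(v+1)(v-1)v^{m-1}=v^{m+1}$, and the move is restarted. When $\TM$ halts, all cells become final in the same step. The length never exceeds $v^2L$, and a step of $\TM$ takes $O(m)$ steps of $\CM$.
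\end{proof}

We may assume that the alphabet of $\CM$ is $\{1,\dots,K\}$, that the letters of each word $f(\sigma)$ are strictly increasing, and that each letter \emph{records} an observation, with every letter of $f(a,i,\chi)$ recording $(i,\chi)$. To arrange this, label each letter produced by a rule with its position in $f(\sigma)$ and with the observation in $\sigma$. Then number the labelled letters so that smaller positions come first. The labels do not influence later steps, and in the initial word we use any fixed label.

\section{Simulating counting machines with tag systems}\label{sec:simulation}

\begin{theorem}\label{thm:main}
Fix form (A), with any permitted $\beta$ and $p$, or form (B). For every Turing machine $\TM$ one can construct a tag system $\Tag$ of this form, and a logspace computable encoding of the inputs of $\TM$ as datawords of linear length, such that $\Tag$ halts on an encoded input if and only if $\TM$ halts on that input. If $\TM$ halts within $t\geqslant2$ steps on an input of length at most $t$, then $\Tag$ halts within $O(t^2\log t)$ steps.
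\end{theorem}

Let $\CM$ be the counting machine for $\TM$. We construct a list system $(H,E)$, and $\Tag$ is the tag system that it defines. A word of $\CM$ is encoded as the list
\begin{equation}\label{eq:encoding}
\enc{a_0\ldots a_{\ell-1}}=\bigl(\xi_{a_k}+HW\pi(k,\ell)\bigr)_{0\leqslant k<\ell},
\end{equation}
for integers $W,\xi_1,\dots,\xi_K$ chosen below. One step of $\CM$ will be simulated by $M+1$ applications of $G$, for a constant $M$.

\subsection{The simulation algorithm}

\subsubsection{Algorithm overview}
We aim to apply Lemma~\ref{lem:separate} to the list~\eqref{eq:encoding}, giving a letter in situation $\sigma$ the weight
\begin{equation}\label{eq:letterweight}
|f(\sigma)|\,W\tau^{M+1}-W+\tau^{s+1}g(\sigma).
\end{equation}
Here $s$ is a constant and $g(\sigma)$ is a small integer. The term $-W$ cancels the dependence on $k$ and $\ell$ in the old encoding, and the first term creates the same dependence in the new encoding. The last term is a signal, and the signals of the other letters tell each letter its observation. Each entry then behaves like one of finitely many numbers $I_\sigma$, one for each situation.

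The set $E$ will have no element congruent to 1 modulo $v$, a large number $n$ of elements congruent to 2, and one element in each other residue class. The element divisible by $v$ is 0. So a number on its own is divided by $\tau$ if its residue is 0, disappears if its residue is 1, and is replaced by $n$ numbers if its residue is 2.

Every $I_\sigma$ has residue 2. We call the $n$ places in $G(I_\sigma)$ \emph{slots}. There are slots for all situations, and those meant for other situations die out. They may first produce further lists of $n$ numbers, but these die out too. Of the slots meant for $\sigma$, the \emph{heirs} survive and become $\enc{f(\sigma)}$, and the \emph{fillers} live just long enough to make the weights exact. Separate slots produce the signal.

The choices are made in the following order: the signals; the constants $r,s,T,V,W$; the number $M$ and a plan for the slots; and finally $H$, the $\xi_a$, and $E$.

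\subsubsection{Signals}\label{sec:signals}
We cannot let every active letter send the signal 1, since the partial sums would be unbounded. Instead, one in every $v$ sends $1-v$. Let $i_0\in\{0,\dots,v-1\}$ satisfy $qi_0+\beta\equiv0\pmod v$, so that $i_0=0$ in form (A) and $i_0=2$ in form (B). Put $S_i=i$ for $0\leqslant i\leqslant i_0$, and $S_i=i-v$ for $i_0<i\leqslant v$. For passive letters let $g(\sigma)=0$, and for active letters let
\[
g(a,i,0)=S_{i+1}-S_i,\qquad g(a,0,1)=1-v.
\]
We code the observations by the integers
\[
o(i,0)=-qS_i,\qquad o(0,1)=\beta(1-v),\qquad o(1,1)=p(1-v).
\]
These $v+2$ codes are distinct. In form (A) the first $v$ are distinct and non-negative and the last two are distinct and negative. In form (B) they are $0,-1,-2,1,-6,-3$. Write $o(\sigma)$ for the code of the observation in $\sigma$, and $o_a$ for the code of the observation recorded by the letter $a$. Finally put
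\[
h(\sigma)=o(\sigma)-\beta g(\sigma),\qquad h_i=pS_i-\beta S_{i+1}\quad(0\leqslant i<v).
\]

\begin{lemma}\label{lem:signals}
(i) If $\sigma_0,\dots,\sigma_{\ell-1}$ are the situations of the letters of a legal word, then $\Pi_k\bigl(g(\sigma_0),\dots,g(\sigma_{\ell-1})\bigr)=h(\sigma_k)$ for all $k$.

(ii) The numbers $h_i$ are pairwise incongruent modulo $v$. If $\sigma$ is a situation of an active letter, then either $g(\sigma)=1-v$ and $h(\sigma)\equiv0\pmod v$, or $g(\sigma)=1$ and $h(\sigma)=h_i\not\equiv0\pmod v$ for some $i$.
\end{lemma}
\begin{proof}
(i) Let $S$ be the sum of all the signals and $S'$ the sum of those to the left of position $k$. The left side is $\beta S-qS'-\beta g(\sigma_k)$. Since $S_0=S_v=0$, the pair $(S,S')$ is $(0,S_i)$ when the observation is $(i,0)$. It is $(1-v,0)$ for the observation $(0,1)$, and $(1-v,1-v)$ for $(1,1)$. In each case $\beta S-qS'=o(\sigma_k)$.

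(ii) For active $a$ we have $h(a,0,1)=0$ and $h(a,i,0)=h_i\equiv-qi-\beta\pmod v$. The last number is congruent to 0 exactly when $i=i_0$. Also $S_{i+1}-S_i$ is $1-v$ for $i=i_0$, and is 1 otherwise.
\end{proof}

\subsubsection{Making unwanted entries die out}
Let $h_\ast$ be the number $h_i$ that is congruent to $-1$ modulo $v$. For an integer $\gamma$ divisible by $v^2$, to be chosen in Lemma~\ref{lem:die}, define
\[
\eps_0=0,\qquad \eps_\rho=h_i-h_\ast+\gamma\quad\text{for }2\leqslant\rho<v,\text{ where }h_i\equiv\rho-1\pmod v.
\]
Then $\eps_\rho\equiv\rho\pmod v$. For $y\in\Zset[1/p]$ with residue $\rho\neq1$ modulo $v$, put
\[
F(y)=(y-\eps_\rho)/\tau.
\]
The map $F$ is a simplified form of $G$, in which the single number $\eps_2$ stands for all $n$ elements of $E$ with residue 2. The \emph{lifetime} of $y$ is the least $t\geqslant1$ with $F^{t-1}(y)\equiv1\pmod v$, and is infinite if there is no such $t$. Multiplying by $\tau^k$ increases the lifetime by $k$.

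\begin{lemma}\label{lem:die}
One can find $\gamma$ and $r\geqslant2$ such that $\eps_2,\dots,\eps_{v-1}$ are positive, and every non-zero difference of two letters or of two observation codes has lifetime at most $r$.
\end{lemma}
\begin{proof}
Adding a multiple of $v^k$ to $\gamma$ changes $F^j(y)$ by a multiple of $v^{k-j}$ for $j\leqslant k$, so it preserves every lifetime that is at most $k$. Start with $\gamma=0$ and treat the finitely many differences in turn. Let $k\geqslant2$ bound the lifetimes of those already treated, and write the next one as $\tau^ly$ with $y\not\equiv0\pmod v$. If $y$ has lifetime at most $k$, there is nothing to do.

Otherwise add $mv^k$ to $\gamma$. The first application of $F$ to $y$ involves $\gamma$, since $y\not\equiv0$. Changes that enter in later applications are divided by $\tau$ fewer times. By induction, for $1\leqslant j\leqslant k$ the change in $F^j(y)$ is congruent to $-mv^k/\tau^j$ modulo $v^{k-j+1}$. Thus the residues of $y,\dots,F^{k-1}(y)$ are unchanged, and that of $F^k(y)$ changes by $-mp^k$. Choose $m$ to make this last residue 1.

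At the end let $r\geqslant2$ bound all the lifetimes, and add a large multiple of $v^r$ to $\gamma$.
\end{proof}

We now fix $\gamma$ and $r$, and set
\[
s=2r+3,\qquad T=s+r+1,\qquad V=pv^4.
\]
We also fix an integer $W\geqslant3V$, divisible by $p$, such that
\begin{equation}\label{eq:W}
W+1\equiv-\tau[r+1]\pmod{v^{T+1}}.
\end{equation}
Note that $(W+1)/\tau$ is an integer. We call a number \emph{transient} if it equals $\tau^ky$ for some $k\geqslant0$ and some $y$ of lifetime at most $r$.

\subsubsection{The plan for the slots}\label{sec:plan}
Let $M>T$ be a large integer, to be fixed in Section~\ref{sec:u}, and put $N=Mv^T$. The slots are grouped into \emph{blocks} of $N$ consecutive slots.

For each situation $\sigma$, with $J=|f(\sigma)|$, there are blocks $B_{\sigma,0},\dots,B_{\sigma,J}$. For $i\geqslant1$ the first slot of $B_{\sigma,i}$ is the $i$th \emph{heir} of $\sigma$. The other slots of these $J+1$ blocks are the \emph{fillers} of $\sigma$. For each active letter $a$ there is a \emph{signal block} $B_a$. The \emph{letter of a block} is the letter of $\sigma$ for $B_{\sigma,i}$, and is $a$ for $B_a$. There is also one \emph{spare} slot outside the blocks. The total number $n$ of slots satisfies
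\[
n\equiv1\pmod{v^T},\qquad n=O(M).
\]

To order the blocks, choose rationals $0<\varphi_1<\dots<\varphi_K<1$, independently of $M$, such that the numbers
\[
\theta_a=\tau^{s+1}o_a-\varphi_a
\]
are distinct. The \emph{type} of the $i$th heir of $\sigma$ is the pair $(a,a')$, where $a$ is the letter of $\sigma$ and $a'$ is the $i$th letter of $f(\sigma)$. Different heirs have different types, because $a'$ records the observation in $\sigma$ and occurs only once in $f(\sigma)$. We put the blocks $B_{\sigma,0}$ first. Next come the blocks with heirs, in lexicographic order of $(a',\theta_a)$. Then come the signal blocks, and last the spare slot. For each $\sigma$ the blocks $B_{\sigma,0},\dots,B_{\sigma,J}$ occur in that order. Number the slots $0,\dots,n-1$.

It is convenient to give each final letter one \emph{final situation} $\sigma$, with $h(\sigma)=0$ and no blocks. For every situation $\sigma$, final or not, Table~\ref{tab:plan} assigns to each slot $j$ a planned value $y_{\sigma,j}$ and a time $t_{\sigma,j}$. In the table, $N'$ is the integer with
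\[
0\leqslant N'<v^T,\qquad N'+p\equiv\tau(1-v-p)\pmod{v^T}.
\]

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|l|l|l}
Row & Slot $j$ & Value $y_{\sigma,j}$ & Time $t=t_{\sigma,j}$\\ \hline
1 & the spare slot & $\tau^r$ & $r+1$\\ \hline
2 & in a block with letter $a'\neq a$ & $\tau^{r+1}(a-a')$ & $r+2\leqslant t\leqslant s-2$\\ \hline
3 & in $B_{\sigma',i}$, where $\sigma'\neq\sigma$ has letter $a$ & $\tau^s(o(\sigma)-o(\sigma'))$ & $s+1\leqslant t\leqslant T-1$\\ \hline
4 & among the first $N-N'-p$ of $B_a$ & $\tau^{s-2}$ & $s-1$\\
 & among the next $N'$ of $B_a$ & $\tau^{s-1}$ & $s$\\
 & among the last $p$ of $B_a$ & $\tau^s(h(\sigma)-h_\ast+\tau)$ & $s+1$ if $g(\sigma)=1-v$\\
 & & & $s+2$ if $g(\sigma)=1$\\ \hline
5 & a filler of $\sigma$ & $\tau^{t-1}$ & $T\leqslant t\leqslant M$\\ \hline
6 & an heir of $\sigma$ & $0$ & $M$\\ \hline
\end{tabular}
\caption{The plan for a situation $\sigma$ with letter $a$. The times of the individual fillers are chosen in Lemma~\ref{lem:fillers}.}\label{tab:plan}
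\end{table}

In rows 1 to 5 the value is transient and the time is its lifetime. For rows 2 and 3 this is Lemma~\ref{lem:die}, and for powers of $\tau$ it is clear. For the last $p$ slots of $B_a$, let $y=h(\sigma)-h_\ast+\tau$ and use Lemma~\ref{lem:signals}(ii). If $g(\sigma)=1-v$, then $y\equiv1\pmod v$. If $g(\sigma)=1$, then $y\not\equiv1\pmod v$ and $F(y)$ is $1$ or $1-\gamma/\tau$. Since $v^2$ divides $\gamma$, the lifetime of $y$ is then 2.

For a transient $y$ with lifetime $t$, let $\nu_k(y)$ be the number of indices $i<k$ with $F^i(y)\equiv2\pmod v$, and put
\[
\omega(y)=\sum_{k=0}^{t-1}\tau^kn^{\nu_k(y)}.
\]
Since $n\equiv1\pmod{v^T}$, we have $\omega(y)\equiv[t]\pmod{v^T}$. The \emph{planned weight} of slot $j$ in situation $\sigma$ is $\lambda_{\sigma,j}=\omega(y_{\sigma,j})$ in rows 1 to 5, and $\lambda_{\sigma,j}=[M]$ in row 6. We write $\lambda_\sigma=(\lambda_{\sigma,0},\dots,\lambda_{\sigma,n-1})$. Thus
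\begin{equation}\label{eq:slotweight}
\lambda_{\sigma,j}\equiv[t_{\sigma,j}]\pmod{v^T},
\end{equation}
with equality in rows 1, 5 and 6. In rows 1 to 4 we have $0<\lambda_{\sigma,j}\leqslant T\tau^Tn^r$.

For a block $B$ and a situation $\sigma$ with letter $a$,
\begin{equation}\label{eq:blockweight}
\sum_{j\in B}\lambda_{\sigma,j}\equiv
\begin{cases}\tau^sg(\sigma)&\text{if }B=B_a,\\ 0&\text{otherwise}\end{cases}
\pmod{v^T}.
\end{equation}
Indeed, if $B\neq B_a$, then the $N$ terms are congruent to each other and $v^T$ divides $N$. If $B=B_a$ and $g(\sigma)=1-v$, the sum is congruent to
\[
N[s-1]+(N'+p)\tau^{s-1}+p\tau^s\equiv(1-v)\tau^s.
\]
If $g(\sigma)=1$, there is the additional term $p\tau^{s+1}=v\tau^s$.

\subsubsection{Making the weights exact}
The fillers turn these congruences into equalities. Keeping $m_t$ fillers alive at time $t$ contributes $m_t\tau^t$ to the weight, so we need expansions in base $\tau$ with non-increasing coefficients.

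\begin{lemma}\label{lem:expansion}
Suppose that $p^{M-1}D$ is an integer, $D\equiv0\pmod{v^T}$, and $D\geqslant v^4\tau^{M-1}$. Then $D=\sum_{t=T}^{M-1}m_t\tau^t$ for some integers $m_t$ with
\[
D\tau^{1-M}+v^2M\geqslant m_T\geqslant m_{T+1}\geqslant\dots\geqslant m_{M-1}\geqslant0.
\]
\end{lemma}
\begin{proof}
Since $1/\tau\leqslant1-1/v$, we have $\sum_{k\geqslant0}\tau^{-k}\leqslant v$ and $\sum_{k\geqslant0}(k+1)\tau^{-k}\leqslant v^2$. With sums over $T\leqslant t<M$, it follows that
\[
P:=\sum\tau^t\leqslant v\tau^{M-1},\qquad Q:=v^2\sum(M-t)\tau^t\leqslant v^4\tau^{M-1}.
\]
Write $D=Q+AP+R$, with $A$ an integer and $0\leqslant R<P$. Then $0\leqslant A\leqslant D\tau^{1-M}$ and $R\equiv0\pmod{v^T}$. Choose digits $\rho_T,\dots,\rho_{M-2}\in\{0,\dots,v-1\}$ in turn so that $R-\sum_{t=T}^{M-2}\rho_t\tau^t\equiv0\pmod{v^{M-1}}$. This difference lies in $p^{1-M}\Zset$, so it equals $\rho_{M-1}\tau^{M-1}$ for an integer $\rho_{M-1}$. The bounds above give $-(v-1)^2\leqslant\rho_{M-1}<v$. The integers $m_t=A+v^2(M-t)+\rho_t$ have the required properties.
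\end{proof}

\begin{lemma}\label{lem:fillers}
For all sufficiently large $M$ the times of the fillers can be chosen so that, for every non-final situation $\sigma$, with heirs $j_1<\dots<j_J$,
\begin{align}
\sum_{j<j_i}\lambda_{\sigma,j}&=\bigl(V+(i-1)W\bigr)\tau^M\qquad(1\leqslant i\leqslant J),\label{eq:left}\\
\sum_{j<n}\lambda_{\sigma,j}&=JW\tau^M+\tau^sg(\sigma)-(W+1)/\tau.\label{eq:total}
\end{align}
\end{lemma}
\begin{proof}
The times chosen in row 5 for $\sigma$ do not affect $\lambda_{\sigma'}$ for $\sigma'\neq\sigma$, so we treat each situation separately. Cut the slots into $J+1$ intervals by cutting just before each heir of $\sigma$. Each interval consists of whole blocks, except that the last also contains the spare slot. Each contains exactly one block $B_{\sigma,i}$, and the last contains all the signal blocks. The equations ask that the intervals have the weights
\[
V\tau^M,\quad W\tau^M,\ \dots,\ W\tau^M,\quad (W-V)\tau^M+\tau^sg(\sigma)-(W+1)/\tau.
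\]

Provisionally give every filler of $\sigma$ the time $T$. For one of the intervals, let $D$ be the required weight minus the provisional weight. By~\eqref{eq:blockweight}, and by~\eqref{eq:W} for the last interval, $D\equiv0\pmod{v^T}$. Since $p$ divides $V$ and $W$, the number $p^{M-1}D$ is an integer.

The first interval contains no heir of $\sigma$. Every other interval contains one, of weight $[M]\leqslant v\tau^{M-1}$. The remaining slots have provisional weight at most $T\tau^Tn^{r+1}$ in total. This is bounded by a polynomial in $M$, whereas $\tau>1$. Since $V\geqslant v^4$ and $W\geqslant3V$, for large $M$ we get
\[
v^4\leqslant D\tau^{1-M}\leqslant vW+1.
\]
Apply Lemma~\ref{lem:expansion}. For large $M$ we have $m_T\leqslant vW+1+v^2M\leqslant N-1$. So we can give the fillers of $\sigma$ in this interval times in $\{T,\dots,M\}$ such that exactly $m_t$ of these times exceed $t$, for each $T\leqslant t<M$. This raises the weight of the interval by exactly $D$.
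\end{proof}

\subsubsection{Defining the word $u$}\label{sec:u}
Put
\[
Z=\beta W-qV,\qquad C=Z\tau^{M+1}-\beta(W+1)-\beta\tau[M],\qquad \kappa=\frac{C}{\tau^{M+1}-1}.
\]
Then $Z>\beta$, and $\kappa$ tends to $Z-\beta/(\tau-1)=Z-p\beta/(v-p)$ as $M\rightarrow\infty$. Fix $M$ so large that Lemma~\ref{lem:fillers} applies and the following two conditions hold.
\begin{itemize}
\item[(M1)] The numbers $\varphi_{a'}+\tau^{-M-1}\theta_a$ lie strictly between 0 and 1, and increase strictly with the lexicographic order of $(a',\theta_a)$.
\item[(M2)] For each letter $a$, the number $\kappa+\tau^{-M-1}\theta_a+p\beta/(v-p)$ is within $1/4$ of $Z$.
\end{itemize}
Fix the times of the fillers by Lemma~\ref{lem:fillers}. The plan is now complete, and it does not depend on $H$ or $E$.

We take $H$ to be a large multiple of $(v-p)p^{M+1}$ with $H\equiv1\pmod{v^T}$. For each letter $a$, let $\xi_a$ be the least multiple of $p^{M+1}$ such that
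\begin{equation}\label{eq:xi}
\xi_a\geqslant H(\kappa+\tau^{-M-1}\theta_a)\qquad\text{and}\qquad\xi_a\equiv\eps_2+\tau^{r+2}a\pmod{v^{T+1}}.
\end{equation}
These choices are possible by the Chinese remainder theorem, and $\xi_a/H$ tends to $\kappa+\tau^{-M-1}\theta_a$ as $H\rightarrow\infty$. For a situation $\sigma$ with letter $a$, put
\begin{equation}\label{eq:I}
I_\sigma=\xi_a+H\tau^{s+1}h(\sigma).
\end{equation}
Note that $I_\sigma\equiv2\pmod v$. Each slot $j$ will be given a position $e_j\equiv2\pmod v$ in $u$. With Lemma~\ref{lem:separate} in mind, we write
\begin{equation}\label{eq:Y}
Y_{\sigma,j}=(I_\sigma-e_j)/\tau+H\Pi_j(\lambda_\sigma).
\end{equation}
This number does not depend on the positions of the other slots.

\emph{Positions of the heirs.} An heir $j$ of type $(a,a')$ is given the position
\begin{equation}\label{eq:heirposition}
e_j=\xi_a-\tau^{M+1}\xi_{a'}+H(\tau^{s+1}o_{a'}+C).
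\end{equation}
This is an integer, and it is congruent to 2 modulo $v$ because $C\equiv0\pmod v$. Suppose $j$ is the $i$th of the $J$ heirs of $\sigma$. Equations~\eqref{eq:left} and~\eqref{eq:total} give
\[
\Pi_j(\lambda_\sigma)=\beta\sum_{k<n}\lambda_{\sigma,k}-q\sum_{k<j}\lambda_{\sigma,k}-\beta[M]
=\tau^MW\pi(i-1,J)+\beta\tau^sg(\sigma)+C/\tau.
\]
Since $h(\sigma)+\beta g(\sigma)=o(\sigma)=o_{a'}$, substitution in~\eqref{eq:Y} yields
\begin{equation}\label{eq:heirvalue}
Y_{\sigma,j}=\tau^M\bigl(\xi_{a'}+HW\pi(i-1,J)\bigr).
\end{equation}

By the definitions of $\kappa$ and $\theta_{a'}$, the ratio $e_j/H$ in~\eqref{eq:heirposition} tends to $\varphi_{a'}+\tau^{-M-1}\theta_a$ as $H\rightarrow\infty$. Using (M1) and (M2), we can therefore fix $H\geqslant\max(4\beta,\eps_2,\dots,\eps_{v-1})$ so large that the following hold.
\begin{itemize}
\item[(H1)] The positions of the heirs lie between 0 and $H$ and increase with the slot number. They are more than $nv^{M+1}$ away from each other and from 0 and $H$.
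\item[(H2)] For each letter $a$, the number $\zeta_a=\xi_a/H+p\beta/(v-p)$ is within $1/2$ of $Z$.
\end{itemize}

\emph{Positions of the other slots.} Give every slot a \emph{home} situation. The slots of $B_{\sigma,i}$ have home $\sigma$. The slots of $B_a$ have as their home one fixed situation $\sigma$ of $a$ with $g(\sigma)=1$. The home of the spare slot is arbitrary. We require that
\begin{equation}\label{eq:home}
Y_{\sigma,j}\equiv y_{\sigma,j}\pmod{v^M}\qquad\text{when $\sigma$ is the home of $j$.}
\end{equation}
For heirs this follows from~\eqref{eq:heirvalue}. For any other slot it prescribes the residue of $e_j$ modulo $v^{M+1}$, and this residue is congruent to $I_\sigma\equiv2$ modulo $v$. Going from left to right, let $e_j$ be the least integer in the prescribed class that exceeds $e_{j-1}$, starting from $e_{-1}=0$. By (H1) we obtain $0<e_0<\dots<e_{n-1}<H$. Finally put
\[
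E=\{0\}\cup\{e_0,\dots,e_{n-1}\}\cup\{\eps_\rho:3\leqslant\rho<v\}.
\]
This defines the list system, and with it $u$ and $\Tag$. Every choice is effective, since $M$ and $H$ can be found by testing the stated conditions.

\subsubsection{Encoding the input}\label{sec:input}
Let $(x_0,\dots,x_{\ell-1})=\enc{a_0\ldots a_{\ell-1}}$ encode the initial word of $\CM$, and define $z_k$ from $x_k$ by the second equation in~\eqref{eq:represent}. Then $z_k$ is an integer, and
\[
z_k=\frac Hp\bigl(\zeta_{a_k}+W\pi(k,\ell)\bigr).
\]
Since $\pi(k+1,\ell)=\pi(k,\ell)-q$, condition (H2) gives $z_0>\dots>z_{\ell-1}\geqslant\beta$. Also $p\,\pi(0,\ell)=\beta\,\pi(\ell-1,\ell)$ and $p(Z+\frac12)<\beta(Z-\frac12)$. Hence $pz_0<\beta z_{\ell-1}$, which is the same as $\beta(z_0-z_{\ell-1})<qz_0$.

The input to $\Tag$ is the word of length $qz_0$ with $c$ at the positions $\beta(z_0-z_k)$ and $b$ elsewhere. It represents $\enc{a_0\ldots a_{\ell-1}}$. It has length $O(\ell)$ and can be computed in logarithmic space from the input of $\TM$.

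\subsection{Correctness of $\Tag$}
We first show how the simulation follows from the behaviour of the single numbers $I_\sigma$, which is given in Lemma~\ref{lem:letter}. That lemma in turn rests on Lemmas~\ref{lem:plan} and~\ref{lem:transient}, which are proved directly from the construction.

\begin{lemma}[Simulation of a step of $\CM$]\label{lem:step}
If a step of $\CM$ takes a legal word $\alpha$ to $\alpha'$, then $G^{M+1}(\enc{\alpha})=\enc{\alpha'}$. If all letters of $\alpha$ are final, then $G^T(\enc{\alpha})$ is empty.
\end{lemma}
\begin{proof}
Let $\alpha=a_0\ldots a_{\ell-1}$ be legal, with situations $\sigma_k$, and put $J_k=|f(\sigma_k)|$. Let $\lambda_k$ be the number~\eqref{eq:letterweight} for $\sigma_k$. By Lemma~\ref{lem:signals}(i) and the linearity of $\Pi_k$,
\[
Y_k:=\xi_{a_k}+HW\pi(k,\ell)+H\Pi_k(\lambda)=I_{\sigma_k}+\tau^{M+1}HW\,\Pi_k(J_0,\dots,J_{\ell-1}).
\]
Lemmas~\ref{lem:translate} and~\ref{lem:letter} give $\wt_{M+1}(Y_k)=\lambda_k$ and
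\[
G^{M+1}(Y_k)=\enc{f(\sigma_k)}+HW\,\Pi_k(J_0,\dots,J_{\ell-1}).
\]
By Lemma~\ref{lem:separate}, $G^{M+1}(\enc\alpha)$ is the concatenation of these lists. By~\eqref{eq:encoding}, this concatenation is $\enc{f(\sigma_0)\ldots f(\sigma_{\ell-1})}=\enc{\alpha'}$.

If all the letters are final, take $\lambda_k=\wt_T(\xi_{a_k})$ instead. By Lemma~\ref{lem:letter}, $\lambda_k\equiv-W\pmod{v^T}$, and so $Y_k\equiv\xi_{a_k}\pmod{v^T}$. By Lemmas~\ref{lem:translate} and~\ref{lem:letter}, $\wt_T(Y_k)=\lambda_k$ and $G^T(Y_k)$ is empty. Now apply Lemma~\ref{lem:separate} with $m=T$.
\end{proof}

\begin{lemma}\label{lem:letter}
If $\sigma$ is a non-final situation, then $G^{M+1}(I_\sigma)=\enc{f(\sigma)}$, and $\wt_{M+1}(I_\sigma)$ is the number~\eqref{eq:letterweight}. If $a$ is a final letter, then $G^T(\xi_a)$ is empty and $\wt_T(\xi_a)\equiv-W\pmod{v^T}$.
\end{lemma}
\begin{proof}
Let $\sigma$ be any situation. Since $I_\sigma\equiv2\pmod v$, the list $G(I_\sigma)$ has the entries $(I_\sigma-e_j)/\tau$ for $0\leqslant j<n$. We apply Lemma~\ref{lem:separate} to this list with $m=M$ and $\lambda=\lambda_\sigma$. The numbers to be checked are the $Y_{\sigma,j}$.

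Suppose $j$ is not an heir of $\sigma$. Then $y_{\sigma,j}$ is transient with lifetime $t=t_{\sigma,j}\leqslant M$, and $Y_{\sigma,j}\equiv y_{\sigma,j}\pmod{v^t}$ by Lemma~\ref{lem:plan}. By Lemmas~\ref{lem:translate} and~\ref{lem:transient}, $G^t(Y_{\sigma,j})$ is empty and $\wt_M(Y_{\sigma,j})=\omega(y_{\sigma,j})=\lambda_{\sigma,j}$.

Suppose $j$ is the $i$th heir of $\sigma$. The only element of $E$ divisible by $v$ is 0. So by~\eqref{eq:heirvalue} each of the first $M$ applications of $G$ to $Y_{\sigma,j}$ just divides by $\tau$. Hence $\wt_M(Y_{\sigma,j})=[M]=\lambda_{\sigma,j}$, and $G^M(Y_{\sigma,j})$ is the $i$th entry of $\enc{f(\sigma)}$.

Lemma~\ref{lem:separate} therefore applies, and it gives
\[
\wt_{M+1}(I_\sigma)=1+\tau\sum_{j<n}\lambda_{\sigma,j}.
\]
For non-final $\sigma$ it also gives $G^{M+1}(I_\sigma)=\enc{f(\sigma)}$, and~\eqref{eq:total} turns the weight into~\eqref{eq:letterweight}. For the final situation of $a$ we have $I_\sigma=\xi_a$, and only rows 1 and 2 of Table~\ref{tab:plan} occur. So $G^{s-1}(\xi_a)$ is already empty. By~\eqref{eq:blockweight} and~\eqref{eq:W}, its weight is congruent to $1+\tau[r+1]\equiv-W$ modulo $v^T$.
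\end{proof}

Each position $e_j$ was chosen with only the home of $j$ in view. The next lemma shows that the slot follows the plan in all other situations as well.

\begin{lemma}\label{lem:plan}
For every situation $\sigma$ and slot $j$ we have $Y_{\sigma,j}\equiv y_{\sigma,j}\pmod{v^t}$, where $t=t_{\sigma,j}$.
\end{lemma}
\begin{proof}
Let $\sigma'$ be the home of $j$, and let $a$ and $a'$ be the letters of $\sigma$ and $\sigma'$. If $\sigma=\sigma'$, the claim follows from~\eqref{eq:home}. Otherwise one of rows 1 to 4 applies, and $t<T$. Put $\Delta=\lambda_\sigma-\lambda_{\sigma'}$. From~\eqref{eq:xi}, \eqref{eq:I}, \eqref{eq:Y}, \eqref{eq:home} and $H\equiv1\pmod{v^T}$ we get
\begin{equation}\label{eq:compare}
Y_{\sigma,j}\equiv y_{\sigma',j}+\tau^{r+1}(a-a')+\tau^s\bigl(h(\sigma)-h(\sigma')\bigr)+\Pi_j(\Delta)\pmod{v^T}.
\end{equation}
By~\eqref{eq:slotweight}, for every slot $k$,
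\begin{equation}\label{eq:delta}
\Delta_k\equiv0\pmod{v^t}\qquad\text{if }t_{\sigma,k}=t_{\sigma',k}\text{ or }\min(t_{\sigma,k},t_{\sigma',k})\geqslant t.
\end{equation}
The spare slot contributes nothing to $\Pi_j(\Delta)$. A block that does not contain $j$ lies wholly on one side of $j$, so its contribution can be read from~\eqref{eq:blockweight}. We now take the four rows in turn.

\emph{Case 1: $j$ is the spare slot.} Here $t=r+1$, and all times in Table~\ref{tab:plan} are at least $r+1$. By~\eqref{eq:delta}, the right side of~\eqref{eq:compare} is congruent to $y_{\sigma',j}=\tau^r$ modulo $v^t$.

\emph{Case 2: $j$ is in a block with letter $a'\neq a$.} Here $t\leqslant s-2$. Every other block contributes a multiple of $v^s$. Each slot of the block containing $j$ has time $t$ in $\sigma$ and time at least $s-1$ in $\sigma'$, so~\eqref{eq:delta} applies to it. Also $y_{\sigma',j}\equiv0\pmod{v^{s-2}}$. Thus $Y_{\sigma,j}\equiv\tau^{r+1}(a-a')\pmod{v^t}$.

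\emph{Case 3: $j\in B_{\sigma',i}$ and $a'=a$.} Each slot of this block has time $t$ in $\sigma$ and time at least $T$ in $\sigma'$, so~\eqref{eq:delta} applies to it. Of the other blocks only $B_a$ can contribute modulo $v^T$. It lies to the right of $j$ and contributes $\beta\tau^s(g(\sigma)-g(\sigma'))$. If $a$ is passive there is no such block, and this expression is 0. Since $y_{\sigma',j}\equiv0\pmod{v^{T-1}}$ and $h+\beta g=o$, we get $Y_{\sigma,j}\equiv\tau^s(o(\sigma)-o(\sigma'))\pmod{v^t}$.

\emph{Case 4: $j\in B_a$.} Here $a'=a$ and $g(\sigma')=1$. Every other block contributes a multiple of $v^T$. The first $N-p$ slots of $B_a$ have the same times in $\sigma$ and $\sigma'$. If $g(\sigma)=1$, so do the last $p$. If $g(\sigma)=1-v$, then $t\leqslant s+1$, and the last $p$ slots have time at least $s+1$ in both situations. So~\eqref{eq:delta} applies to all of $B_a$, and
\[
Y_{\sigma,j}\equiv y_{\sigma',j}+\tau^s\bigl(h(\sigma)-h(\sigma')\bigr)\pmod{v^t}.
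\]
For the last $p$ slots the right side equals $y_{\sigma,j}$. For the others it is congruent to $y_{\sigma,j}$, because $t\leqslant s$.
\end{proof}

It remains to show that $F$ correctly describes the fate of a transient number under $G$. The point is that when such a number is replaced by $n$ numbers, all $n$ behave alike for as long as they survive.

\begin{lemma}\label{lem:transient}
If $y$ is transient with lifetime $t$, then $|G^k(y)|=n^{\nu_k(y)}$ for $k<t$, and $G^t(y)$ is empty. In particular, $\wt_m(y)=\omega(y)$ for all $m\geqslant t$.
\end{lemma}
\begin{proof}
Let $j$ be a slot with home $\sigma$. Modulo $v^r$ we have $Y_{\sigma,j}\equiv0$ by~\eqref{eq:home}, we have $(I_\sigma-\eps_2)/\tau\equiv0$ by~\eqref{eq:xi} and~\eqref{eq:I}, and all planned weights are congruent to $[r]$ by~\eqref{eq:slotweight}. So~\eqref{eq:Y} gives
\begin{equation}\label{eq:alike}
(\eps_2-e_j)/\tau+H\pi(j,n)[r]\equiv0\pmod{v^r}\qquad(0\leqslant j<n).
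\end{equation}

We now use induction on $t$. If $t=1$, then $y\equiv1\pmod v$ and $G(y)$ is empty. If $t>1$, then $F(y)$ is transient with lifetime $t-1$. When $y\not\equiv2\pmod v$, the list $G(y)$ has the single entry $F(y)$, and the claim follows.

Suppose that $y\equiv2\pmod v$. Then $\tau$ does not divide $y$, so $t\leqslant r$. The entries of $G(y)$ are the numbers $(y-e_j)/\tau$. Apply Lemma~\ref{lem:separate} to this list with $m=t-1$ and every $\lambda_j$ equal to $\omega(F(y))$. This weight is congruent to $[t-1]$, and hence to $[r]$, modulo $v^{t-1}$. By~\eqref{eq:alike},
\[
Y_j=(y-e_j)/\tau+H\pi(j,n)\,\omega(F(y))\equiv(y-\eps_2)/\tau=F(y)\pmod{v^{t-1}}.
\]
By Lemma~\ref{lem:translate} and the induction hypothesis, $\wt_{t-1}(Y_j)=\omega(F(y))$, so Lemma~\ref{lem:separate} applies. It gives $|G^{k+1}(y)|=n\,|G^k(F(y))|$ for $0\leqslant k\leqslant t-1$, which completes the induction.
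\end{proof}

\subsection{Halting and complexity analysis}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start $\Tag$ on the dataword from Section~\ref{sec:input}, and let $X$ be the list that it represents. If $\TM$ does not halt, then by Lemmas~\ref{lem:counting} and~\ref{lem:step} every list $G^k(X)$ is non-empty. By Lemma~\ref{lem:taglist}, $\Tag$ runs forever. If $\TM$ halts, then $\CM$ reaches a word of final letters. By Lemma~\ref{lem:step} the list then becomes empty, and by Lemma~\ref{lem:taglist} the system $\Tag$ halts.

For the time bound, let $w$ represent the encoding of a word of length $\ell$. In~\eqref{eq:represent} we have $\beta y_0<|w|$, so $z_0>|w|(1/q-1/\beta)\geqslant|w|/\beta^2$. By~\eqref{eq:encoding}, $z_0=O(\ell)$, and hence $|w|=O(\ell)$. Each use of Lemma~\ref{lem:taglist} takes linear time, and so multiplies the length by at most a constant. Since $M$ is a constant, a step of $\CM$ takes $O(\ell)$ steps of $\Tag$, and so does the final erasure. By Lemma~\ref{lem:counting}, $\CM$ makes $O(t\log t)$ steps on words of length $O(t)$. The total is $O(t^2\log t)$.
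\end{proof}

Take $\TM$ to be a universal Turing machine, use form (A) with $\beta=3$ and $p=2$, and write 0 for $b$ and 1 for $c$. This gives the following.

\begin{corollary}\label{cor:post}
There is a word $u\in\{0,1\}^\ast$ such that the tag system $0\rightarrow00$, $1\rightarrow u$ with deletion number 3 is universal. In particular, its halting problem is undecidable.
\end{corollary}

\section{The boundary for Post's problem of tag}

\begin{theorem}\label{thm:classification}
Let $\mu,\beta\geqslant1$. If $(\mu-1)(\beta-1)\leqslant1$, then the halting and reachability problems are decidable for $\TS(\mu,\beta)$. Otherwise $\TS(\mu,\beta)$ contains a fixed system for which both problems are undecidable.
\end{theorem}
\begin{proof}
The inequality holds exactly when $\mu=1$, or $\beta=1$, or $\mu=\beta=2$. If $\mu=1$, a dataword is determined by its length, which changes by the same amount at every step, so both problems are decidable. They are decidable for $\beta=1$ by~\cite{Cook1966,Wang1963}, and for $\mu=\beta=2$ by~\cite{DeMol2010}.

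In the remaining cases either $\beta\geqslant3$ and $\mu\geqslant2$, or $\beta=2$ and $\mu\geqslant3$. Apply Theorem~\ref{thm:main} to a universal Turing machine, using form (A) with $p=1$ in the first case and form (B) in the second. Add unused symbols until there are $\mu$. The resulting system has an undecidable halting problem. It halts if and only if it reaches one of the finitely many words of length less than $\beta$, so its reachability problem is undecidable too.
\end{proof}

\subsection{Prediction and cyclic tag systems}
The \emph{prediction problem} for a fixed tag system asks, given a dataword and a number $t$ in unary, whether the system halts within $t$ steps. Woods and Neary~\cite{WoodsNeary2006} showed that 2-tag systems with large alphabets simulate Turing machines in polynomial time. Theorem~\ref{thm:main} shows that polynomial time simulation is possible in every undecidable class.

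\begin{corollary}
If $(\mu-1)(\beta-1)\geqslant2$, then $\TS(\mu,\beta)$ contains a system whose prediction problem is P-complete under logspace reductions.
\end{corollary}
\begin{proof}
Direct simulation puts the problem in P. For hardness, apply Theorem~\ref{thm:main} to a Turing machine that halts in polynomial time on the words of a P-complete language and runs forever on all other words. Map each input to its encoding together with the polynomial time bound from the theorem.
\end{proof}

A \emph{cyclic tag system}~\cite{Cook2004} is a list of binary words, called appendants, that are used in cyclic order, one per step. A step deletes the first bit of the dataword, and appends the current appendant if that bit was 1. Cook's translation of tag systems into cyclic tag systems uses $\mu\beta$ appendants, so it gives a short list only when both parameters are small.

\begin{corollary}
There is a universal cyclic tag system with six appendants, four of them empty. It is undecidable whether this system reduces a given dataword to the empty word.
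\end{corollary}
\begin{proof}
Take the universal system $b\rightarrow b$, $c\rightarrow u$ with deletion number 3 from Theorem~\ref{thm:main}. Following~\cite{Cook2004}, let $\psi$ be the morphism with $\psi(b)=10$ and $\psi(c)=01$, and take the appendants $\psi(b)$ and $\psi(u)$ followed by four empty words. If $|w|\geqslant3$, then six steps on $\psi(w)$ simulate one tag step on $w$, and the dataword stays non-empty. When the tag system halts on an encoded input, its dataword has length 1 or 2 and begins with $b$. The cyclic tag system then appends $\psi(b)$ once more and erases its dataword within six steps.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS2008}
S.~Akiyama, C.~Frougny, and J.~Sakarovitch.
Powers of rationals modulo 1 and rational base number systems.
\emph{Israel Journal of Mathematics}, 168:53--91, 2008.

\bibitem{Cocke1964}
J.~Cocke and M.~Minsky.
Universality of tag systems with $P=2$.
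\emph{Journal of the ACM}, 11(1):15--20, 1964.

\bibitem{Cook2004}
M.~Cook.
Universality in elementary cellular automata.
\emph{Complex Systems}, 15(1):1--40, 2004.

\bibitem{Cook1966}
S.~A. Cook.
The solvability of the derivability problem for one-normal systems.
\emph{Journal of the ACM}, 13(2):223--225, 1966.

\bibitem{DeMol2008}
L.~De~Mol.
Tag systems and Collatz-like functions.
\emph{Theoretical Computer Science}, 390(1):92--101, 2008.

\bibitem{DeMol2009}
L.~De~Mol.
On the boundaries of solvability and unsolvability in tag systems. Theoretical and experimental results.
In \emph{The Complexity of Simple Programs}, volume~1 of \emph{EPTCS}, 2009. arXiv:0906.3329.

\bibitem{DeMol2010}
L.~De~Mol.
Solvability of the halting and reachability problem for binary 2-tag systems.
\emph{Fundamenta Informaticae}, 99(4):435--471, 2010.

\bibitem{HalavaSalo}
V.~Halava and V.~Salo.
The Post correspondence problem with four pairs.
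arXiv:2612.09469, 2026.

\bibitem{Lagarias}
J.~C. Lagarias.
The $3x+1$ problem: an overview.
arXiv:2111.02635.

\bibitem{Maslov1964}
S.~Ju. Maslov.
On E.~L. Post's ``tag problem'' (in Russian).
\emph{Trudy Matematicheskogo Instituta imeni V.~A. Steklova}, 72, 1964.

\bibitem{Minsky1961}
M.~Minsky.
Recursive unsolvability of Post's problem of ``tag'' and other topics in theory of Turing machines.
\emph{Annals of Mathematics}, 74(3):437--455, 1961.

\bibitem{Neary2013}
T.~Neary.
Undecidability in binary tag systems and the Post correspondence problem for four pairs of words.
arXiv:1312.6700, 2013.

\bibitem{Neary2015}
T.~Neary.
Undecidability in binary tag systems and the Post correspondence problem for five pairs of words.
In \emph{STACS 2015}, volume~30 of \emph{LIPIcs}, pages 649--661, 2015.

\bibitem{NearyWoods2006}
T.~Neary and D.~Woods.
P-completeness of cellular automaton Rule 110.
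In \emph{ICALP 2006}, volume 4051 of \emph{LNCS}, pages 132--143, 2006.

\bibitem{NearyWoodsSurvey}
T.~Neary and D.~Woods.
The complexity of small universal Turing machines: a survey.
arXiv:1110.2230, 2011.

\bibitem{Post1943}
E.~L. Post.
Formal reductions of the general combinatorial decision problem.
\emph{American Journal of Mathematics}, 65(2):197--215, 1943.

\bibitem{Post1965}
E.~L. Post.
Absolutely unsolvable problems and relatively undecidable propositions: account of an anticipation.
In M.~Davis, editor, \emph{The Undecidable}, pages 340--433. Raven Press, 1965.

\bibitem{Wang1963}
H.~Wang.
Tag systems and lag systems.
\emph{Mathematische Annalen}, 152:65--74, 1963.

\bibitem{WoodsNeary2006}
D.~Woods and T.~Neary.
On the time complexity of 2-tag systems and small universal Turing machines.
In \emph{FOCS 2006}, pages 439--446, 2006.

\end{thebibliography}

\end{document}
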